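# ON THE BEAUVILLE–VOISIN RELATION FOR ANTICANONICAL DIVISORS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beauville and Voisin showed that a K3 surface carries a zero-cycle $o$ such that $(x,x)-(x,o)-(o,x)+(o,o)$ is rationally trivial for every point $x$. It is an open problem whether the same holds for Calabi–Yau varieties. We prove that it does for every smooth anticanonical divisor in every Fano manifold, and we deduce a vanishing theorem for modified diagonals.

**1.** We work over $\mathbb C$, and Chow groups have rational coefficients. For a zero-cycle $z$ on a smooth projective variety $X$ we write $z^2=z\times z\in \mathrm{CH}_0(X^2)$. Given $o\in\mathrm{CH}_0(X)$ of degree $1$, consider the relation
$$(x-o)^2=0\qquad\text{for all } x\in X. \tag{$*$}$$

On a K3 surface, $(*)$ holds for the canonical class of Beauville and Voisin [2]. Voisin [13] and Fu [4] decomposed the small diagonal of general Calabi–Yau hypersurfaces and complete intersections in projective space, and their formulas imply $(*)$. Bazhov [1] found a canonical zero-cycle on Calabi–Yau hypersurfaces in homogeneous varieties. In all these cases the ambient variety has a cell decomposition. For a Calabi–Yau variety of odd dimension, $(*)$ is a special case of Voisin's conjecture [11] that $z\times z'=-z'\times z$ for zero-cycles of degree $0$. See Vial [10] for the meaning of such relations in terms of birational motives.

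Number the factors of $X\times X^m$ from $0$ to $m$ and put $\xi_j=[\Delta_{0j}]-\mathrm{pr}_j^*(o)$. O'Grady's modified diagonal [9] is the push-forward $\Gamma^m(X,o)$ of $\xi_1\cdots\xi_m$ to $X^m$.

Our result is the following. It makes no assumption on the Chow groups of the ambient variety, and $X$ need not be general.

**2.** *Theorem. — Let $Y$ be a Fano manifold of dimension $n+1\geq 3$ and let $i\colon X\hookrightarrow Y$ be a smooth anticanonical divisor. There is a class $o\in \mathrm{CH}_0(X)$ of degree $1$ such that*

(i) *$(x-o)^2=0$ for every $x\in X$;*

(ii) *$\Gamma^m(X,o)=0$ for $m\geq 2n+2$.*

**3.** *Remark.* We do not treat all Calabi–Yau varieties. Nor do we prove that all products of cycles of complementary positive codimensions are multiples of $o$, as is done for complete intersections in [13] and [4]. The bound in (ii) is the one that Voisin [14] obtains for varieties swept out by elliptic curves supporting $o$. We do not claim that it is optimal.

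The self-correspondences of $X$ used below are a variant of Voisin's K-correspondences [12]. Curves tangent to a local divisor are studied by McDuff and Siegel [7]. Lemma 5 is a familiar argument for log Calabi–Yau pairs; compare Keel and Yu [5]. In Lemma 8 we compare the weight of a diagonal cycle under push-forward with the weights of its factors, as Moonen and Yin [8] do for abelian varieties.

**4.** By a *pointed curve* we mean a non-constant morphism $f\colon \mathbb P^1\to Y$ with a marked point $p_0$, up to isomorphism. Degrees are taken with respect to $-K_Y$. If $f$ does not map into $X$, its *contact* at a point is the multiplicity of that point in $f^*X$.

For $y\in Y$ let $M_d(y)$ be the fibre over $y$ of the evaluation map on the stack $\overline M_{0,1}(Y,d)$ of stable maps. Near a free pointed curve without automorphisms, $M_d(y)$ is a smooth variety of dimension $d-2$. Let $s$ be a function on a neighbourhood of $y$ with $s(y)=0$, and choose on the universal curve a fibre coordinate $t$ that vanishes at $p_0$. The expansion
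$$s\circ f=a_1t+a_2t^2+\cdots$$
defines local functions $a_k$ on $M_d(y)$. When $y=x$ lies on $X$, we take for $s$ a local equation of $X$.

For $x\in X$ and $d\geq 2$, let $Z_d(x)$ be the set of pointed curves of degree $d$ with $f(p_0)=x$ and with contact $d-1$ at $p_0$. For such a curve $f^{-1}(X)$ has exactly one other point, which we call the residual point. If $x_f\in X$ is its image, then
$$\Lambda_f:=i^*f_*[\mathbb P^1]=(d-1)\,x+x_f\qquad\text{in }\mathrm{CH}_0(X). \tag{1}$$

**5.** *Lemma. — Let $x\in X$ be very general and let $f$ be a pointed curve of degree $d$ with $f(p_0)=x$.*

(i) *The curve $f$ is free and does not map into $X$.*

(ii) *Its contact at $p_0$ is at most $d-1$.*

(iii) *If $f\in Z_d(x)$, then $f$ has no automorphisms and $a_1,\dots,a_{d-2}$ are local coordinates on $M_d(x)$ at $f$.*

*Proof.* As $K_X$ is trivial, $X$ is not uniruled. Hence no rational curve in $X$ passes through $x$. The non-free curves form countably many irreducible families, each of which sweeps out a proper subvariety of $Y$; see [6], II.3. If such a subvariety contained $X$ it would be equal to $X$, and $X$ would be uniruled. This gives (i).

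Now suppose that the contact $c$ at $p_0$ is $d-1$ or $d$. Choose a coordinate $t$ with $f^*X=c\,[0]+(d-c)[\infty]$, and put $E=f^*T_Y(-\log X)$. This bundle has degree $0$.

The morphisms $\mathbb P^1\to Y$ that pull $X$ back to this divisor form a scheme of finite type. Stratify it by smooth varieties. A tangent vector to a stratum at $f$ gives a section of $E$. Generic smoothness, applied to evaluation at $0$ on each stratum, therefore shows that $H^0(E)\to T_xX$ is surjective. The kernel of $E_0\to T_xX$ is spanned by $s\partial_s$, and the section $f_*(t\partial_t)$ has value $c\cdot s\partial_s$ at $0$. Hence $H^0(E)\to E_0$ is surjective. As $\deg E=0$, it follows that $E$ is trivial.

If $c=d$, then $f_*(t^2\partial_t)$ is a non-zero section of $E$ that vanishes at $0$. This is impossible, which proves (ii).

Let $c=d-1$. An automorphism of $f$ fixes $0$ and $\infty$, and it is trivial because the contact at $\infty$ is $1$. The tangent space of $M_d(x)$ at $f$ is
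$$H^0\bigl(f^*T_Y(-[0])\bigr)\big/\langle f_*(t\partial_t),\,f_*(t^2\partial_t)\rangle .$$
Let $v$ represent a vector that is killed by $da_1,\dots,da_{d-2}$. Then $ds(v)$ vanishes to order at least $d-1$ at $0$. Subtracting a multiple of $f_*(t^2\partial_t)$ preserves this property, and allows us to assume that $v(\infty)$ is tangent to $X$. Now $v$ is a section of $E$ whose image in $T_xX$ is zero. Since $E$ is trivial, $v$ is a multiple of $f_*(t\partial_t)$. This proves (iii). ∎

**6.** We shall control degenerations by counting zeros. Let $f_\lambda\colon C_\lambda\to Y$ be a family of stable maps over a disc, with $C_\lambda\cong\mathbb P^1$ for $\lambda\neq 0$ and with $f_0(C_0)\not\subset X$. Let $K$ be a connected component of $f_0^{-1}(X)$. Define its *weight* to be the degree of $f_0|_K$ plus the sum of the contacts, at points of $K$, of the components of $C_0$ that do not map into $X$. The weight is positive.

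The number of points of $f_\lambda^*X$ that tend to $K$, counted with multiplicity, equals the weight of $K$. Indeed, take a small neighbourhood of $K$ in $C_0$ bounded by circles, and deform it to a region in $C_\lambda$. Both numbers are the degree of $-K_Y$ on this region, relative to the trivialization on the boundary given by the equation of $X$.

If $f_0(K)$ is a point $x$, the same count applies to the zeros of $s_\lambda\circ f_\lambda$, for any holomorphic family of functions $s_\lambda$ near $x$ with $s_0=s$.

Suppose that $K$ contains a point that maps to a very general $x\in X$. By Lemma 5(i) we have $f_0(K)=\{x\}$. Let $C_1,\dots,C_r$ be the non-contracted components that meet $K$, and let $d_j$ be the degree of $C_j$. As $C_0$ is a tree, $C_j$ meets $K$ in a single point, say with contact $c_j$. Lemma 5(ii) and the ampleness of $-K_Y$ give
$$\mathrm{weight}(K)=\sum_{j=1}^r c_j\;\leq\;\sum_{j=1}^r (d_j-1)\;\leq\;\deg(f_0)-r. \tag{2}$$

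**7.** *Lemma. —* (i) *For very general $x\in X$ the set $Z_d(x)$ is finite. Its cardinality $N_d$ and the two classes*
$$\sum_{f\in Z_d(x)}\Lambda_f\in\mathrm{CH}_0(X),\qquad \sum_{f\in Z_d(x)}\Lambda_f^2\in\mathrm{CH}_0(X^2)$$
*do not depend on $x$.*

(ii) *There is a $d\geq 3$ with $N_d>0$.*

*Proof.* Let $P\to Y$ be the vector bundle with fibres $\mathfrak m_y/\mathfrak m_y^{d-1}$. Let $M\subset \overline M_{0,1}(Y,d)$ be the open locus of free pointed curves without automorphisms. It is smooth over $Y$ of relative dimension $d-2$. Define $I\subset M\times_YP$ by the condition that the jet pulls back to zero modulo $t^{d-1}$. Locally this is given by $d-2$ equations. The closure $\bar I$ of $I$ in $\overline M_{0,1}(Y,d)\times_YP$ is proper over $P$.

Let $p\in P$ be the jet of $s$ at a very general point $x\in X$, and consider a point of $\bar I$ over $p$. It is the limit of a family in $I$, whose jets we represent by functions $s_\lambda$ with $s_0=s$. By point 6, the component $K$ that contains the marked point has weight at least $d-1$. Then (2) gives $r=1$, $d_1=d$ and $c_1=d-1$. By stability there are no contracted components. So the fibre of $\bar I$ over $p$ is $Z_d(x)$.

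By Lemma 5(iii), the map $\bar I\to P$ is étale along this fibre. Hence $p$ lies in the largest open set $U\subset P$ over which $\bar I$ equals $I$ and is finite étale. As $U$ is connected, $N_d$ does not depend on $x$.

The universal curve gives cycle classes on $I_U\times X$ and $I_U\times X^2$ whose restrictions over $f$ are $\Lambda_f$ and $\Lambda_f^2$. Push them forward to $U$ and extend them over the projective completion $\bar P$ of $P$. We obtain correspondences from $\bar P$ to $X$ and to $X^2$ that send $p$ to the two sums in (i). Now $Y$ is rationally connected ([6], V.2), so all points of the projective bundle $\bar P$ are rationally equivalent. This proves (i).

For (ii), choose a very free embedding $f\colon\mathbb P^1\to Y$; see [6], II.3 and IV.3. Its degree $d$ is at least $3$. Write its normal bundle as $\bigoplus_{j=1}^n\mathcal O(b_j)$, with $b_j\geq 1$ and $\sum b_j=d-2$. Near $y=f(0)$ choose analytic coordinates $(t,u_1,\dots,u_n)$ in which $f(t)=(t,0)$, and in which $\partial_{u_j}$ induces the standard generator $e_j$ of $\mathcal O(b_j)$ on $\mathbb A^1$.

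The tangent space of $M_d(y)$ at $f$ has basis $t^ke_j$, for $1\leq k\leq b_j$. The function
$$\sigma=\sum_j t^{\,b_1+\cdots+b_{j-1}}\,u_j$$
vanishes on the curve. The derivative of $\sigma\circ f$ in the direction $t^ke_j$ is $t^{\,k+b_1+\cdots+b_{j-1}}$, and these monomials are exactly $t,\dots,t^{d-2}$. So $I\to P$ is étale at $(f,\sigma)$. In particular it is dominant, and $N_d>0$. ∎

**8.** *Lemma. — Suppose that $N_d>0$, and put $o_d=\frac1{dN_d}\sum_{f\in Z_d(x)}\Lambda_f$, a class of degree $1$.*

(i) *For very general $x$ we have $\sum_{f\in Z_d(x)}(x_f-o_d)=-(d-1)N_d\,(x-o_d)$.*

(ii) *There is a class $w_d\in\mathrm{CH}_0(X^2)$ such that $(x-o_d)^2=w_d$ for every $x\in X$.*

*Proof.* Write $o=o_d$ and $N=N_d$, and put $\lambda_f=\Lambda_f-d\,o$. By (1),
$$x_f-o=\lambda_f-(d-1)(x-o). \tag{3}$$
As $\sum\lambda_f=0$, this gives (i). By Lemma 7(i), the class $v=\sum\lambda_f^2$ does not depend on $x$.

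The correspondence $\xi_1\xi_2$ defines a linear map $q\colon\mathrm{CH}_0(X)\to\mathrm{CH}_0(X^2)$ that sends a point $x$ to $(x-o)^2$. We compute $\sum q(x_f)$ in two ways. Applying $q$ to (i) gives
$$\sum q(x_f)=dN\,q(o)-(d-1)N\,q(x).$$
Squaring (3) and summing over $f$ gives
$$\sum q(x_f)=v+(d-1)^2N\,q(x).$$
Hence $d(d-1)N\,q(x)=dN\,q(o)-v$, and $q$ takes the same value $w_d$ at all very general points.

Every point of $X$ is rationally equivalent to a cycle of degree $1$ supported on very general points, as one sees by moving it on a curve that joins it to a very general point. This gives (ii). ∎

**9.** It remains to show that the constant in Lemma 8(ii) vanishes. From now on let $d$ be the smallest integer $\geq3$ with $N_d>0$, and fix a very general point $x\in X$.

Let $T\subset\overline M_{0,3}(Y,d)$ be the reduced locally closed subvariety of maps $f\colon(\mathbb P^1,p_0,p_1,p_2)\to Y$ with
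$$f(p_0)=x,\qquad f^*X=(d-2)[p_0]+[p_1]+[p_2].$$
For such a map, choose a coordinate $u$ on $\mathbb P^1$ with a pole at $p_0$. Let $c\,u^{2-d}$ be the leading term of $s\circ f$ at $p_0$. The number
$$\varphi(f)=c\cdot\bigl(u(p_2)-u(p_1)\bigr)^{2-d}$$
does not depend on the choice of $u$, and $\varphi$ is an invertible function on $T$.

Let $S$ be the disjoint union of the smooth projective models of the one-dimensional irreducible components of $T$. The map $f\mapsto(f(p_1),f(p_2))$ gives a morphism $\pi\colon S\to X^2$.

**10.** *Lemma. — As cycles on $X^2$ we have*
$$\pi_*\mathrm{div}(\varphi)=(d-1)\sum_{f\in Z_d(x)}\bigl[(x,x_f)+(x_f,x)\bigr]+Q+R .$$
*Here $R$ is a combination of points $(a,b)$ with $a=b$ in $\mathrm{CH}_0(X)$. If $d=4$, then $Q$ is the sum of the points $(x_f,x_g)$ over all ordered pairs $f\neq g$ in $Z_2(x)$. If $d\neq4$, then $Q=0$.*

*Proof.* A point of $S$ determines a limit stable map $h\colon (C,p_0,p_1,p_2)\to Y$, and its image under $\pi$ is $(h(p_1),h(p_2))$. Give the marked points the multiplicities $d-2$, $1$ and $1$. By point 6, the weight of a connected component of $h^{-1}(X)$ is the sum of the multiplicities of the marked points on it.

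Let $K$ be the component that contains $p_0$, and use the notation of (2). That inequality leaves three cases.

(a) *Exactly one of $p_1$, $p_2$ lies on $K$, and $r=1$.* Then $C_1$ is an element $f$ of $Z_d(x)$. The component $K$ is a contracted $\mathbb P^1$ with two marked points, and the third marked point is the residual point of $f$. The image under $\pi$ is $(x,x_f)$ or $(x_f,x)$.

Conversely, let $f\in Z_d(x)$. By Lemma 5(iii), the equations $a_1=\cdots=a_{d-3}=0$ define a smooth germ of a curve in $M_d(x)$, with parameter $\epsilon=a_{d-2}$. For small $\epsilon\neq0$, the divisor cut out by $X$ has two simple points besides $p_0$. One is near the residual point. The other is at
$$t=-\epsilon/a_{d-1}(f)+O(\epsilon^2).$$
The two ways of labelling them give exactly two points of $S$ of type (a) for this $f$, each with local parameter $\epsilon$. With $u=1/t$ we have $c=\epsilon$, and $u(p_2)-u(p_1)$ has a simple pole at $\epsilon=0$. So $\varphi$ vanishes to order $d-1$ at both points. This accounts for the first term.

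(b) *Neither $p_1$ nor $p_2$ lies on $K$, and $r=2$.* Now equality holds throughout (2). Hence $C_j\in Z_{d_j}(x)$, with $d_j\geq2$ and $d_1+d_2=d$. The minimality of $d$ forces $d_1=d_2=2$, and so $d=4$. The curve $C$ consists of a contracted component that carries $p_0$, and two tails $f,g\in Z_2(x)$ whose residual points are $p_1$ and $p_2$. If $f=g$, the point contributes to $R$.

Conversely, let $f\neq g$ be elements of $Z_2(x)$. Consider the corresponding stable map $h\in M_4(x)$, with $p_1$ and $p_2$ forgotten. It has no automorphisms, and $H^1(h^*T_Y(-p_0))=0$ because both tails are free. So $M_4(x)$ is a smooth surface at $h$, on which the smoothing parameters $\epsilon_1,\epsilon_2$ of the two nodes are local coordinates.

Choose a coordinate $u$ on the contracted component, with a pole at $p_0$, and extend it to the family. Let the nodes be at $u=u_1$ and $u=u_2$. Near the $j$th node the family has equation $z_jt_j=\epsilon_j$, where $z_j$ restricts to $u-u_j$ on the contracted component and $t_j$ is a coordinate on the tail.

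On that tail $s\circ h=\alpha_jt_j+\cdots$ with $\alpha_j\neq0$, and on the contracted component $s\circ h=0$. The term of first order in $\epsilon$ of the pull-back of $s$ is therefore a rational function of $u$ with polar part $\alpha_j\epsilon_j/(u-u_j)$ at $u_j$. It has no other poles, and it vanishes at $p_0$. So it equals
$$\frac{\alpha_1\epsilon_1}{u-u_1}+\frac{\alpha_2\epsilon_2}{u-u_2}.$$
Taking $t=1/u$ we find, to first order,
$$a_1=\alpha_1\epsilon_1+\alpha_2\epsilon_2,\qquad a_2=\alpha_1u_1\epsilon_1+\alpha_2u_2\epsilon_2 .$$

As $u_1\neq u_2$, the equation $a_1=0$ defines a smooth germ of a curve with parameter $a_2$, along which both nodes are smoothed. Thus the ordered pair $(f,g)$ gives exactly one point of $S$. There $c=a_2$, and $u(p_2)-u(p_1)$ tends to $u_2-u_1$. So $\varphi$ has a simple zero. This accounts for $Q$.

(c) *Neither $p_1$ nor $p_2$ lies on $K$, and $r=1$.* By stability $K=\{p_0\}$, and $C_1$ has contact $d-2$ at $p_0$. If $p_1$ and $p_2$ lie on the same connected component of $h^{-1}(X)$, their images are equal or are joined by a chain of rational curves in $X$. The point then contributes to $R$.

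Suppose that they lie on different components, and let $\rho\colon C\to C_1$ be the retraction. By Lemma 5(ii) there is a point $p'\neq p_0$ of $C_1$ that maps to $X$. The component $K'$ of $h^{-1}(X)$ through $p'$ has positive weight. So it contains exactly one of $p_1$, $p_2$, and its weight is $1$. It follows that $C_1$ is the only component of $C$ that meets $K'$ without being contained in it. Hence $K'=\rho^{-1}(p')$.

The points $p_0$, $\rho(p_1)$ and $\rho(p_2)$ are therefore distinct. The coordinate $u$, normalized by $u(p_1)=0$ and $u(p_2)=1$, converges to a coordinate on $C_1$, and $\varphi$ converges to the leading coefficient of $s\circ h|_{C_1}$ at $p_0$. So $\varphi$ has neither a zero nor a pole at this point of $S$. ∎

**11.** *Proof of the Theorem.* Take $o=o_d$, with $d$ as in point 9. Let $\Phi$ be the endomorphism of $\mathrm{CH}_0(X^2)$ given on points by
$$\Phi(a,b)=(a,a)-(a,b)-(b,a)+(b,b)=(a-b)^2 .$$
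We apply $\Phi$ to the cycle of Lemma 10, which is rationally trivial. Clearly $\Phi(R)=0$. If $Q\neq0$ then $N_2>0$, and Lemma 8 in degree $2$ gives
$$\Phi(Q)=2N_2\sum_{f\in Z_2(x)}(x_f-o_2)^2-2\Bigl(\sum_{f\in Z_2(x)}(x_f-o_2)\Bigr)^2=2N_2^2\,w_2-2N_2^2\,w_2=0 .$$
The same lemma in degree $d$ gives
$$\sum_{f\in Z_d(x)}(x-x_f)^2=2N_d\,w_d+2(d-1)N_d\,w_d=2dN_d\,w_d .$$
We conclude that $4d(d-1)N_d\,w_d=0$. Hence $w_d=0$, which proves (i).

For (ii) we use the following principle of Bloch and Srinivas [3]. If $V$ and $W$ are smooth projective varieties and a class on $V\times W$ restricts to zero on every fibre $\{v\}\times W$, then it is supported over a proper closed subset of $V$.

We claim that, for $2k\leq m$, the class $\xi_1\cdots\xi_{2k}$ is supported on $Z\times X^m$ for some closed $Z\subset X$ of codimension at least $k$. This is clear for $k=0$. Suppose that it holds for $k$. Since we use rational coefficients, the class is a sum of push-forwards from varieties $V\times X^m$, where $V$ is a resolution of a component of $Z$.

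By (i), the pull-back of $\xi_{2k+1}\xi_{2k+2}$ to $V\times X^m$ vanishes on every fibre over $V$. It is therefore supported over a proper closed subset of $V$, and the projection formula gives the claim for $k+1$.

For $k=n+1$ the set $Z$ is empty. So $\xi_1\cdots\xi_m=0$ if $m\geq 2n+2$, and then $\Gamma^m(X,o)=0$. ∎
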